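\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmrk}[theorem]{Remark}
\newenvironment{remark}{\begin{rmrk}\em}{\end{rmrk}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\tmu}{\widetilde{\mu}}
\newcommand{\avg}{\overline{\mu}}
\newcommand{\mavg}{\overline{m}}
\newcommand{\fam}{\mathcal{P}}
\newcommand{\test}{\mathcal{T}}
\newcommand{\sing}{\mathcal{S}}
\newcommand{\Hz}{\mathbb{H}_0}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\area}{\mathrm{area}}
\newcommand{\qed}{\hfill{\small Q.E.D.}\par\medskip}
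\newcommand{\proof}{\noindent\textsc{Proof.} }
\newcommand{\proofof}[1]{\noindent\textsc{Proof of #1.} }

\begin{document}

\title{\textbf{Aperiodic Lorentz gases:\\ local equilibrium and infinite mixing}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every planar Lorentz gas with finite horizon and uniformly bounded geometry is global-local and global-global mixing, both in discrete and in continuous time. We also show that the time averages of global observables converge almost everywhere to their infinite-volume averages. The arrangement of the scatterers is arbitrary: no periodicity, randomness or recurrence is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}

Dispersing billiards are the basic mechanical systems for which the approach to equilibrium can be proved. On a torus with finitely many convex scatterers the dynamics is mixing, by a theorem of Sinai \cite{s}, and much more is known; see the monograph of Chernov and Markarian \cite{cm}.

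The system that such billiards are meant to model is the Lorentz gas, a particle moving among infinitely many scatterers in the plane. Its invariant measure $\mu$ is infinite, so there is no equilibrium probability for the particle to converge to. Lenci \cite{limix} proposed to use instead the infinite-volume average $\avg$, which is defined on a class of bounded functions called \emph{global observables}. The dynamics $T$ is \emph{global-local mixing} if
\begin{equation}\label{intro}
 \lim_{n\to\infty}\int F\circ T^n\,d\nu=\avg(F)
\end{equation}
for all such $F$ and all probability measures $\nu\ll\mu$. It is \emph{global-global mixing} if any two global observables decorrelate.

For uniformly hyperbolic systems on an extended space, the published proofs of (\ref{intro}) that we know of depend on exact or approximate periodicity. In \cite{lmaps}, which is our starting point, both properties are proved for translation-invariant expanding maps of $\R$. There (\ref{intro}) is left open, apart from an example, as soon as the map is changed on a bounded set. Dolgopyat and N\'andori \cite{dn} used local limit theorems to prove both properties for periodic Lorentz gases, and for mechanical systems that are well approximated by periodic ones at infinity.

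Much less is available for gases that are far from periodic; cf.\ \cite[\S5.6.3]{dl}. Trevi\~no and Zelerowicz \cite{tz} obtained a form of global-global mixing for gases built on repetitive tilings of finite local complexity, which have a compact factor. A general aperiodic gas, \emph{if recurrent}, is ergodic \cite{laplg}, and Canestrari and Lenci \cite{cl} have recently shown that it is then K-mixing. This implies that the integral in (\ref{intro}) forgets $\nu$ asymptotically. It does not say whether the integral converges, or to what.

Here we prove both mixing properties for \emph{all} planar Lorentz gases with finite horizon and bounded geometry, for the collision map and for the flow. The convergence is uniform with respect to the place where the particle is released. We also prove a pointwise ergodic theorem for global observables, a question studied in \cite{lm,dln} for other systems. For instance, in every such gas the velocity of the particle becomes uniformly distributed on the circle as $t\to\infty$. We obtain no rates of convergence.

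Without periodicity there is no Fourier analysis, and we use entropy in its place. In $n$ steps the particle can reach only polynomially many cells, so at most times very little entropy is produced. We show that, at such times, a coarse-grained density of the particle is almost a function of the future itinerary, and also almost a function of the past one. It is thus nearly constant along both stable and unstable manifolds, and a uniform Hopf argument shows that it is locally nearly constant. Monotonicity then takes us from most times to all times.

Several ingredients have predecessors. Deriving flatness from small entropy production is familiar for random walks \cite{kv,bdky} and in hydrodynamic limits \cite{gpv}, and our choice of a time scale by pigeonholing resembles Tao's entropy decrement argument \cite{t}. Hopf's argument was used to prove mixing by Babillot \cite{b}. Standard families are due to Chernov and Dolgopyat \cite{cd}. Lemma \ref{lem-hopf} is a uniform version of Sinai's local ergodic theorem, which we prove by means of sets of finite perimeter.

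\medskip
Section \ref{sec-setup} introduces the model and states a local equilibrium theorem. Section \ref{sec-im} contains the definitions of infinite mixing and the results about them. The proofs are in Section \ref{sec-proofs}. Two auxiliary geometric lemmas are placed in the Appendix.

\section{Setup and local equilibrium}\label{sec-setup}

Let $\{O_\alpha\}$ be a countable collection of open, bounded, convex subsets of $\R^2$, the \emph{scatterers}. We assume that, for some positive numbers $\kappa_m,\kappa_M,\tau_m,\tau_M$:
\begin{itemize}
\item[(A1)] each $\partial O_\alpha$ is $C^3$, and its curvature $\kappa$, as a function of arclength, satisfies $\kappa_m\le\kappa\le\kappa_M$ and $|\kappa'|\le\kappa_M$;
\item[(A2)] $d(\alpha,\beta):=\mathrm{dist}(O_\alpha,O_\beta)\ge\tau_m$ for $\alpha\ne\beta$;
\item[(A3)] every segment of length $\tau_M$ meets a scatterer.
\end{itemize}
A particle moves with unit speed in $Q:=\R^2\setminus\bigcup_\alpha O_\alpha$ and is reflected elastically at the boundary. This defines a flow $\Phi^t$ on $\X:=Q\times S^1$, which preserves the Lebesgue measure $m$.

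The collision space is $\M:=\bigsqcup_\alpha\M_\alpha$, where $\M_\alpha:=\partial O_\alpha\times[-\pi/2,\pi/2]$. For $x=(r,\ph)\in\M_\alpha$, the coordinate $r$ is the arclength and $\ph$ is the angle between the outgoing velocity and the normal. We choose its sign so that $\sin\ph$ is the component of the velocity in the direction of increasing $r$. Let $\tau(x)\in[\tau_m,\tau_M]$ be the free path and $T$ the collision map. It is invertible and preserves $d\mu=\cos\ph\,dr\,d\ph$. The numbers $\mu(\M_\alpha)$ are bounded above and below, and a disc of radius $R\ge1$ meets $O(R^2)$ scatterers.

We use the flat distance $d$ on each cylinder $\M_\alpha$, and declare different cylinders to be infinitely far apart. A \emph{modulus} is a non-decreasing function $\omega$ with $\omega(0+)=0$.

\begin{definition}
A function $F:\M\to\R$ is \emph{regular} if it is bounded and
\[
 |F(x)-F(y)|\le\omega\big(d(x,y)+d(Tx,Ty)\big)
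\]
for some modulus $\omega$. A function on $\X$ is \emph{regular} if it is bounded and uniformly continuous.
\end{definition}

Bounded uniformly continuous functions on $\M$ are regular, and so is $\tau$. We write $\nu(F)$ for $\int F\,d\nu$. Our first result says that the law of the particle eventually looks, on any bounded scale, like a multiple of $\mu$.

\begin{theorem}\label{thm-le}
Assume (A1)--(A3). Let $\nu\ll\mu$ be a probability measure, and let $p_n$ be the function whose value on $\M_\alpha$ is $p_n(\alpha):=\nu(T^{-n}\M_\alpha)/\mu(\M_\alpha)$. Then, as $n\to\infty$:
\begin{itemize}
\item[(a)] $\nu(F\circ T^n)-\mu(Fp_n)\to0$ for every regular $F$;
\item[(b)] $\sum_{\alpha,\beta:\,d(\alpha,\beta)\le R}|p_n(\alpha)-p_n(\beta)|\to0$ for every $R>0$.
\end{itemize}
\end{theorem}

\proof Section \ref{subs-le}.

\section{Infinite mixing}\label{sec-im}

\subsection{Generalities}

We follow the definitions of \cite{limix,lmaps}. Let $V$ denote a square in $\R^2$ with sides parallel to the axes, and let $\mu_V$ be $\mu$ conditioned on the position being in $V$. The notation $V\nearrow\R^2$ means that the side of $V$ tends to infinity, and that the limit is uniform in the location of $V$.

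A \emph{global observable} is a regular function $F$ for which
\[
 \avg(F):=\lim_{V\nearrow\R^2}\mu_V(F)
\]
exists. A \emph{local observable} is a function $g\in L^1(\mu)$. The two notions of mixing are
\begin{align}
 \lim_{n\to\infty}\mu\big((F\circ T^n)g\big)&=\avg(F)\,\mu(g),\tag{GLM2}\\
 \lim_{V\nearrow\R^2,\ n\to\infty}\mu_V\big((F\circ T^n)G\big)&=\avg(F)\,\avg(G),\tag{GGM2}
\end{align}
for all global $F,G$ and all local $g$. In the second limit no relation is imposed between $n$ and the size of $V$.

We call a collection of local observables \emph{uniform} if they are regular, with a common bound and a common modulus, and each of them vanishes for positions outside some disc of a common radius. The discs may be located anywhere.

The same definitions apply to the flow, with $\X,m,\Phi^t$ in place of $\M,\mu,T^n$.

\subsection{Results for the map and the flow}

\begin{theorem}\label{thm-map}
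Assume (A1)--(A3), and let $F$ be a global observable on $\M$. Then:
\begin{itemize}
\item[(a)] {\rm(GLM2)} holds for every $g\in L^1(\mu)$, and the convergence is uniform over every uniform collection of $g$;
\item[(b)] {\rm(GGM2)} holds for every global observable $G$;
\item[(c)] $\frac1n\sum_{j=0}^{n-1}F\circ T^j\to\avg(F)$ almost everywhere.
\end{itemize}
\end{theorem}

\proof Section \ref{subs-map}.

\begin{theorem}\label{thm-flow}
Assume (A1)--(A3), and let $F$ be a global observable on $\X$. Then assertions (a) and (b) of Theorem \ref{thm-map} hold for the flow, and $\frac1t\int_0^tF\circ\Phi^s\,ds\to\mavg(F)$ almost everywhere.
\end{theorem}

\proof Section \ref{subs-flow}.

\begin{remark}
Among regular functions, the global observables are the only ones for which Theorem \ref{thm-map}\emph{(a)} can hold. Suppose that it holds for $F$, with some number $b$ in place of $\avg(F)$. Summing over a partition of unity, we find that $\mu_V(F\circ T^n)$ is close to $b$ for a fixed large $n$ and all large $V$. By the invariance of $\mu$, this average differs from $\mu_V(F)$ by $O(n/\mathrm{side}(V))$. So $F$ is global and $\avg(F)=b$.
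\end{remark}

Which functions are global depends in general on the table. However, continuous functions of the velocity on $\X$, and of $\ph$ on $\M$, have the same average over all large squares. They are therefore global on every table, which gives the following.

\begin{corollary}
Assume (A1)--(A3). For every absolutely continuous initial distribution, the velocity at time $t$ converges in law to the uniform distribution on $S^1$, and the angle at the $n$th collision converges in law to $\frac12\cos\ph\,d\ph$.
\end{corollary}

\section{Proofs}\label{sec-proofs}

We begin with the facts about dispersing billiards on which the proofs rest. We then state Theorem \ref{thm-main}, from which all the results above will be derived.

\medskip\noindent
\textbf{Convention.} The letters $C,c$ denote positive constants which may change from line to line. They may depend on the parameters fixed so far, but never on the scatterer, the curve or the time under consideration. The length of a curve $W$ is $|W|$.
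\medskip

A curve in $\M_\alpha$ is \emph{unstable} if its slope $d\ph/dr$ lies in $[\kappa_m,\kappa_M+1/\tau_m]$, and \emph{stable} if its slope lies in the opposite interval. Such curves have bounded length. In each $\M_\alpha$, the discontinuity set $\sing^+$ of $T$ is contained in a bounded number of stable curves, and the discontinuity set $\sing^-$ of $T^{-1}$ in a bounded number of unstable curves. A \emph{stable manifold} is a curve $W$ such that, for all $n\ge0$, $T^n$ is continuous on $W$ and $T^nW$ is stable.

Fix a large integer $j_0$ and cut $\M$ into \emph{strips} along the lines $|\ph|=\pi/2-j^{-2}$, $j\ge j_0$. Set $\Hz:=\{|\ph|<\pi/2-j_0^{-2}\}$. A stable manifold is \emph{homogeneous} if each $T^nW$, $n\ge0$, lies in one strip. Let $r^s(x)$ be the supremum of the lengths by which a homogeneous stable manifold extends on both sides of $x$. Unstable manifolds and $r^u$ are defined by time reversal. A \emph{u-curve} is an unstable curve that lies in one strip and whose curvature is bounded by a fixed large constant.

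A \emph{standard curve} is a curve given as $W=T^nW_0$, where $W_0$ is a straight unstable segment, $T^n$ is continuous on $W_0$, and each $T^jW_0$, $0\le j\le n$, lies in one strip. It carries the probability measure $\nu_W$ which is the image of the normalized measure $\cos\ph\,dr$ on $W_0$. The \emph{components} of $T^kW$ are obtained by cutting, at each of the $k$ steps, at the discontinuities and at the boundaries of the strips. They are again standard curves.

There is $\lambda\in(0,1)$ such that the following statements and their time reversals hold.
\begin{itemize}
\item[(B1)] (Hyperbolicity.) If $W$ is unstable and $T^n$ is continuous on $W$, then $T^nW$ is unstable and $|W|\le C\lambda^n|T^nW|$. If $W$ is a stable manifold, $|T^nW|\le C\lambda^n|W|$.
\item[(B2)] (Curvature and distortion.) Standard curves and homogeneous unstable manifolds are u-curves. The logarithm of the density of $\nu_W$ with respect to arclength is $\frac13$-H\"older, with constant $C$.
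\item[(B3)] (Growth.) If $W$ is standard and $T^n_*\nu_W=\sum_ic_i\nu_{W_i}$ is the decomposition into components, then $\sum_ic_i/|W_i|\le C\lambda^n/|W|+C$.
\item[(B4)] (Size of stable manifolds.) On a u-curve, the set $\{r^s<\eps\}$ has length at most $C\eps$.
\item[(B5)] (Absolute continuity.) The holonomy $x\mapsto x'$ between two u-curves along homogeneous stable manifolds is absolutely continuous. Its Jacobian satisfies $|\log J(x)|\le C(\gamma+d(x,x')^{1/3})$, where $\gamma$ is the angle between the tangents at $x$ and $x'$. In particular, $C^{-1}\le J\le C$.
\end{itemize}
See \cite[Chaps.~4, 5, 7]{cm}, and \cite{syz} for constant cones and constants that are uniform in the table. These references deal with a torus, but the estimates are local: their proofs use only the bounds (A1)--(A3) along the orbits of the curves involved, and neither finiteness of the measure nor recurrence. In particular, the one-step expansion behind (B3) and (B4) requires only that $\sing^+$ cut a short unstable curve into boundedly many pieces, all but one of which land near $\partial\M$. For the hyperbolic structure of aperiodic gases see also \cite{laplg,cl}.

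The estimates hold for every large $j_0$, with constants depending on it. Standard curves will always refer to one fixed $j_0$. In Section \ref{subs-hopf} we use (B4) and (B5) with larger values as well.

To treat the map and the flow together, we record the time of each collision. Set
\[
 \tM:=\M\times\R,\qquad \tT(x,s):=(Tx,s+\tau(x)),\qquad \sigma_t(x,s):=(x,s+t).
\]
The maps $\tT$ and $\sigma_t$ commute and preserve $\tmu:=\mu\otimes ds$. The first variation of the length of a segment gives
\begin{equation}\label{contact}
 d\tau=T^*(\sin\ph\,dr)-\sin\ph\,dr.
\end{equation}
A \emph{lift} of a curve in $\M$ is a curve above it in $\tM$ along which $ds=\sin\ph\,dr$. It is at most twice as long. By (\ref{contact}), $\tT$ maps lifts to lifts.

A \emph{clock} on a standard curve $W=T^nW_0$ is a function $t_W:=t_0+\sum_{j=1}^n\tau\circ T^{-j}$, with $t_0\in\R$. By (\ref{contact}) and (B1), clocks are uniformly Lipschitz.

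Fix $u\in(0,1]$. A \emph{family} is a compactly supported probability measure $P$ on $\tM$, presented as the law of $(x,t_W(x)+U)$. Here $(W,t_W)$ is a random standard curve with a clock, $x$ has conditional law $\nu_W$, and $U$ is independent and uniform on $[0,u]$. Let $Z(P)$ be the mean of $1/|W|$. The measure $P_n:=\tT^n_*P$ is a family too. We denote by $\nu_n$ its marginal on $\M$, and set $p_n(\alpha):=\nu_n(\M_\alpha)/\mu(\M_\alpha)$. Define
\[
 \fam=\fam(u,Z):=\{P:\ Z(P_n)\le Z\text{ for all }n\ge0\}.
\]
This class is invariant under $\tT$ and $\sigma_t$. By (B3), $P\in\fam(u,CZ(P)+C)$. Foliating by segments of slope $\kappa_m$ gives two examples:
\begin{itemize}
\item the normalized restriction of $\tmu$ to a cube of small side $u$, at distance at least $u$ from $\partial\tM$, is a family with $Z(P)\le C(u)$;
\item the normalized restriction of $\mu$ to $\M_\alpha$ is the marginal of a family with $Z(P)\le C$, because the $j$th strip has measure $O(j^{-5})$ and its segments have length of order $j^{-3}$.
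\end{itemize}
We always take $Z$ so large that finite mixtures of the latter families belong to $\fam$.

Finally, fix a modulus with $\omega(t)\ge2t$. Let $\test$ be the set of Borel functions $\psi:\tM\to[-1,1]$ such that
\[
 |\psi(z)-\psi(z')|\le\omega\Big(\sup_{n\ge0}|T^nW|\Big)
\]
whenever $z,z'$ are the endpoints of a lift of a stable manifold $W$. For signed measures, let $\|\cdot\|$ be the supremum of the integrals over $\psi\in\test$. Let $\|\cdot\|_w$ be the supremum over $1$-Lipschitz $\psi$ with $|\psi|\le1$, so that $\|\cdot\|_w\le\|\cdot\|$. For measures on $\M$ we use only the $\psi$ that do not depend on $s$. Since $\test\circ\tT\subseteq\test$, \emph{the dynamics does not increase $\|\cdot\|$}.

\begin{theorem}\label{thm-main}
For all $u,Z,\omega$ and $R$, the following quantities tend to zero as $n\to\infty$, uniformly in $P\in\fam$:
\[
 \|\nu_n-p_n\mu\|,\qquad\sum_{d(\alpha,\beta)\le R}|p_n(\alpha)-p_n(\beta)|,\qquad\sup_{|t|\le1}\|\sigma_{t*}P_n-P_n\|.
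\]
\end{theorem}

The proof occupies Sections \ref{subs-sm}--\ref{subs-le}, where $u,Z,\omega$ are fixed.

\subsection{Smoothing}\label{subs-sm}

A small translation of a family has little effect on its future. For $h\in\R^3$, let $P^h$ be the translate of $P$ by $h$ in the coordinates $(r,\ph,s)$. Functions are extended by zero to $|\ph|>\pi/2$.

\begin{lemma}\label{lem-couple}
Let $P\in\fam$ and $|h|\le\eps$. There is a measure on pairs $(z,z')$, of mass at least $1-C\eps^{1/3}$ and with marginals bounded by $P$ and $P^h$, such that $z,z'$ are the endpoints of a lift of a stable manifold of length at most $C\eps$.
\end{lemma}

\proof Write $h=(h',h'')\in\R^2\times\R$ and consider one curve $W$ of the family. Remove an arc of length $C\eps$ from each end and translate the rest by $h'$. Since $W$ is uniformly transversal to the boundaries of the strips, the resulting curve $W'$ lies in the same strip as $W$, and is a u-curve.

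Stable and unstable curves are uniformly transversal. So there is a constant $C'$ with the following property: if $x\in W$ is at distance at least $C'\eps$ from the ends of $W$ and $r^s(x)\ge C'\eps$, then its homogeneous stable manifold meets $W'$ at a point $x'$ within distance $C\eps$. By (B2) and (B4), the remaining $x$ have $\nu_W$-measure at most $C\eps/|W|$. We discard them.

The points $x$ and $x'-h'$ are $C\eps$-close on $W$. By (B2) and (B5), both the Jacobian of $x\mapsto x'$ and the ratio of the densities of $\nu_W$ at these two points are $1+O(\eps^{1/3})$. The lift of the stable arc takes $(x,s)$ to $(x',s+O(\eps))$. Clocks being Lipschitz, it takes the interval $t_W(x)+[0,u]$ into $t_W(x'-h')+h''+[0,u]$, except for a portion of length $O(\eps)$, which we discard as well.

Multiply the measure of the surviving pairs by $1-C\eps^{1/3}$ and average over $W$. Since $Z(P)\le Z$, the result has the required properties.
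\qed

Let $\chi_\eps$ be a standard radial mollifier supported in the ball of radius $\eps$.

\begin{corollary}\label{cor-weak}
For every $\eta>0$ there is $\eta'>0$ such that, for $P,P'\in\fam$, $\|P-P'\|_w\le\eta'$ implies $\|P-P'\|\le\eta$. The same holds for their marginals on $\M$.
\end{corollary}

\proof Let $\psi\in\test$. Averaging Lemma \ref{lem-couple} over $h$ gives $|P(\psi)-P(\psi*\chi_\eps)|\le C\eps^{1/3}+\omega(C\eps)$, and likewise for $P'$. The function $\psi*\chi_\eps$ is bounded by 1 and $C/\eps$-Lipschitz, and it is independent of $s$ if $\psi$ is. Choose $\eps$ and then $\eta'$.
\qed

\subsection{Entropy}

Fix a small $\rho>0$, on which the constants may now depend. Let $\xi$ be a partition of $\tM$ by a grid of coordinate \emph{boxes} with sides in $[\rho/2,\rho]$. Let $\partial\xi$ be the union of their boundaries, which contains $\partial\tM$. Set $\xi_a^b:=\bigvee_{j=a}^b\tT^{-j}\xi$. Every box $B$ satisfies $c\le\tmu(B)\le1$, and, since $\tau\le\tau_M$,
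\begin{equation}\label{growth}
 \tT^jB\text{ meets at most }C(1+|j|)^3\text{ boxes},\qquad j\in\mathbb{Z}.
\end{equation}
For $P\in\fam$ and integers $0\le a\le b$, define
\[
 D[a,b]:=\sum_{A\in\xi_a^b}P(A)\log\frac{P(A)}{\tmu(A)}.
\]
The sum has finitely many non-zero terms. By convexity, $D[a,b]$ does not decrease when the interval $[a,b]$ is enlarged.

\begin{lemma}\label{lem-ent}
There is $C_1$ such that, for all $P\in\fam$ and $0\le a\le b$,
\[
 0\le D[a,b]-D[a,a]\le C_1,\qquad |D[a,a]-D[b,b]|\le C_1\log(2+b-a).
\]
\end{lemma}

\proof Up to a bounded term, $-D[a,a]$ is the Shannon entropy of the box occupied at time $a$. By (\ref{growth}), the conditional entropy of the box at time $b$ given the box at time $a$ is at most $C\log(2+b-a)$, and the same is true with $a$ and $b$ exchanged. This proves the second estimate.

For the first one we may take $a=0$, since $\fam$ and $\tmu$ are invariant. Let $P^\xi$ be the measure which agrees with $P$ on $\xi$ and is proportional to $\tmu$ on each box. Then $D[0,b]-D[0,0]=\int\log w\,dP$, where $w$ is the density of $P$ with respect to $P^\xi$ on $\xi_0^b$.

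Unstable curves are uniformly transversal to the grid, $U$ has a bounded density, and $Z(P_j)\le Z$. Hence the $\eps$-neighborhood of $\partial\xi$ has $P_j$-measure at most $C\eps$, for all $j$ and $\eps$. Summing over $j$, we see that, for any constant $C'$,
\[
 d(\tT^jz,\partial\xi)>C'\lambda^j\eps\quad\text{for all }j\ge0,
\]
except on a set of $z$ of $P$-measure $O(\eps)$. Let $(z,z')$ be a pair from Lemma \ref{lem-couple}, with $z$ not exceptional and $C'$ large. By (B1), $z'$ visits the same boxes as $z$ at all times $j\ge0$, and it belongs to $\Omega:=\{d(\cdot,\partial\xi)>\eps\}$. Averaging over $h$ we get, for every union $A$ of elements of $\xi_0^b$,
\[
 P(A)\le C\eps^{1/3}+(P*\chi_\eps)(A\cap\Omega).
\]
On $B\cap\Omega$, for $B$ a box, the Lebesgue density of $P*\chi_\eps$ is at most $C\eps^{-3}P(B)$, and $\cos\ph\ge c\eps$. So the last term is at most $C\eps^{-4}P^\xi(A)$. Optimizing in $\eps$ yields $P(A)\le CP^\xi(A)^{1/13}$. In particular $w$ exists. Since $P^\xi(w>t)\le1/t$, we have $P(w>t)\le Ct^{-1/13}$, whence $\int\log w\,dP\le C$.
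\qed

\begin{definition}\label{def-bal}
We say that $P\in\fam$ is \emph{$\delta$-balanced} if there are Borel functions $f:\tM\to[0,\infty)$ and $e:\tM\to[0,\infty]$, with $f$ bounded and compactly supported, such that:
\begin{itemize}
\item[(i)] $f\tmu$ and $P$ give the same mass to every box;
\item[(ii)] the relative entropy of $f\tmu$ with respect to $P^\xi$ is at most $C_1+1$;
\item[(iii)] $\tmu(e)\le\delta$, and $|f(z)-f(z')|\le e(z)+e(z')$ whenever $z,z'$ lie on a lift of a stable or of an unstable manifold.
\end{itemize}
\end{definition}

If a probability $\pi$ has relative entropy $H$ with respect to $\pi'$, then $\pi(E)\le(H+\log2)/|\log\pi'(E)|$ for every set $E$. Thus \emph{(ii)} implies that, for $\theta\le1/2$,
\begin{equation}\label{ui}
 \tmu(E\cap B)\le\theta\text{ for all boxes }B\quad\Longrightarrow\quad\int_Ef\,d\tmu\le\frac{C}{|\log\theta|}.
\end{equation}
The constant does not depend on $\delta$. The next proposition is the main step.

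\begin{proposition}\label{prop-bal}
For every $\delta>0$ there is $L$ such that, for every $P\in\fam$, both $P_n$ and $P_{n+1}$ are $\delta$-balanced for some $n\le L$.
\end{proposition}

\proof Take large integers $k_1,I,N$, with $N\ge K:=4^Ik_1$, and set
\[
 \phi(k):=\frac1N\sum_{n=K}^{K+N-1}D[n,n+k].
\]
The function $\phi$ is non-decreasing and $\phi(K)-\phi(0)\le C_1$. So $\phi(4k)-\phi(k)\le C_1/I$ for some $k=4^ik_1$, $0\le i<I$. For this $k$ define
\begin{align*}
 \Delta(n):={}&\big(D[n-2k,n+2k]-D[n+k,n+2k]\big)\\
 &+\big(D[n-2k,n+2k]-D[n-2k,n-k]\big).
\end{align*}
Both brackets are non-negative. By Lemma \ref{lem-ent}, shifting the range of summation in $\phi$ by at most $K$ changes its value by at most $CK\log N/N$. Therefore the mean of $\Delta(n)+\Delta(n+1)$ over $K\le n<K+N$ is at most
\[
 \zeta:=4C_1/I+CK\log N/N.
\]
Given $k_1$, we can make $\zeta\le1$ as small as we wish by choosing $I$ and then $N$. There is $n\le L:=K+N$ with $\Delta(n),\Delta(n+1)\le\zeta$. It remains to prove that $\Delta(n)\le\zeta$ makes $P_n$ $\delta$-balanced.

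Let $f,f^+,f^-$ be the densities of $P_n$ with respect to $\tmu$ on the partitions $\xi_{-2k}^{2k}$, $\xi_k^{2k}$, $\xi_{-2k}^{-k}$, respectively. Property \emph{(i)} is clear. The two brackets in $\Delta(n)$ equal $\int f\log(f/f^\pm)\,d\tmu$, so Pinsker's inequality gives $\tmu(|f-f^\pm|)\le\sqrt{2\zeta}$. The relative entropy in \emph{(ii)} is
\begin{align*}
 D[n-2k,n+2k]-D[n,n]&\le\zeta+D[n+k,n+2k]-D[n,n]\\
 &\le\zeta+D[n,n+2k]-D[n,n]\le1+C_1.
\end{align*}

For \emph{(iii)}, let $E$ be the set of $z$ such that $d(\tT^jz,\partial\xi)\le C\lambda^{|j|}$ for some $|j|\ge k$. By (\ref{growth}) and the invariance of $\tmu$,
\[
 \tmu(E\cap B)\le C\sum_{j\ge k_1}j^3\lambda^j
\]
for every box $B$. (Polynomial growth is used in this way in \cite{laplg}.) Put
\[
 e:=|f-f^+|+|f-f^-|+f1_E,
\]
with $f:=0$ and $e:=\infty$ on the null set where $f$ is undefined. By (\ref{ui}), $\tmu(e)\le\delta$ if $k_1$ is large and $\zeta$ is small.

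Let $z,z'$ lie on a lifted stable manifold. If they belong to the same element of $\xi_k^{2k}$, then $f^+(z)=f^+(z')$. If not, for some $j\ge k$ the $j$th image of the arc between them meets $\partial\xi$. By (B1), both points then belong to $E$, provided the constant in its definition is large. In either case $|f(z)-f(z')|\le e(z)+e(z')$. Unstable manifolds are treated in the same way, with $f^-$.
\qed

\subsection{A uniform Hopf argument}\label{subs-hopf}

We need some notation, which depends on an auxiliary choice of $j_0$. Let $\Sigma^s_t(x)$ be the point of the homogeneous stable manifold of $x$ at which the local coordinate $\kappa_mr-\ph$ has increased by $t$. It exists when $r^s(x)>C|t|$. Define $\Sigma^u_t$ likewise, using $\kappa_mr+\ph$. Set
\[
 \Gamma_\eps:=\{x\in\Hz:\ r^s(x),r^u(x)\ge C_2\eps\}.
\]
Here $C_2$ is so large that, for $x,y\in\Gamma_\eps$ with $d(x,y)\le\eps$, the homogeneous stable manifold of $x$ meets the homogeneous unstable manifold of $y$ within distance $C_2\eps/2$ of both points. We call the intersection point $[x,y]$. The estimates that we use about these objects are collected in Lemma \ref{lem-app} of the Appendix.

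\begin{lemma}\label{lem-hopf}
For every $\eta>0$ there is $C_\eta$ with the following property. Let $A,N\subseteq\M_\alpha$ be Borel sets such that $1_A(x)=1_A(x')$ whenever $x,x'\notin N$ lie on a common stable or unstable manifold. Then
\[
 \min\{\mu(A),\mu(\M_\alpha\setminus A)\}\le\eta+C_\eta\,\mu(N).
\]
\end{lemma}

\proof Otherwise there are such sets $A_i,N_i\subseteq\M_{\alpha_i}$ with $\mu(N_i)\to0$, for which the minimum exceeds $\eta$. We may assume that the perimeters of the $O_{\alpha_i}$ converge. We identify all the cylinders with a limit cylinder by rescaling $r$. The scaling factors tend to 1 and do not affect the estimates below.

Fix $j_0$. If $x,y\in\Gamma_\eps$, $d(x,y)\le\eps$, and none of $x,y,[x,y]$ belongs to $N_i$, then $1_{A_i}(x)=1_{A_i}(y)$. By Lemma \ref{lem-app}\emph{(b)},
\begin{equation}\label{bv}
 \eps^{-2}\iint_{x,y\in\Hz,\ d(x,y)\le\eps}|1_{A_i}(x)-1_{A_i}(y)|\,dx\,dy\le C\eps+C\mu(N_i).
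\end{equation}
Let $\chi_\eps$ now be a planar mollifier. On compact subsets of $\Hz$, the left-hand side bounds, up to a constant, the $L^1$ norms of $1_{A_i}-1_{A_i}*\chi_\eps$ and of $\eps\nabla(1_{A_i}*\chi_\eps)$.

Since $j_0$ and $\eps$ are arbitrary, the first bound shows that a subsequence of $1_{A_i}$ converges in $L^1$, to $1_A$ say. The set $A$ is neither null nor of full measure. The second bound shows that $\nabla(1_A*\chi_\eps)$ stays bounded in $L^1_{\rm loc}$ as $\eps\to0$. Hence $A$ has locally finite perimeter in the open cylinder. The cylinder is connected, so the perimeter is not zero. By De Giorgi's theorem \cite[Thm.~3.59]{afp}, there are an interior point $x_0$ and a half-plane $\Pi$, with $x_0\in\partial\Pi$, such that
\begin{equation}\label{halfplane}
 \area\big((A\triangle\Pi)\cap B(x_0,2a)\big)=o(a^2),\qquad a\to0.
\end{equation}

By time reversal we may assume that $dr\,d\ph\ge0$ along the line $\partial\Pi$. This line is then uniformly transversal to stable curves. Choose $j_0$ so that $x_0\in\Hz$. Let $Y\subset\Pi$ be the rectangle of height $ba$ whose base is the segment of $\partial\Pi$ of length $a$ centered at $x_0$. For $t=\pm Cba$, with the appropriate sign, $\Sigma_t^s$ moves every point of $Y$ at which it is defined out of $\Pi$.

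Apply Lemma \ref{lem-app}\emph{(c)} to the segments of $Y$ parallel to the base. It shows that, for small $a$, $\Sigma^s_t$ is undefined on at most a fraction $Cb$ of $Y$. Fix $b$ so small that this fraction is below $1/2$ and the image of $Y$ stays in $B(x_0,2a)$.

If $x\in Y$ and $x':=\Sigma^s_t(x)$ is defined, then $x\notin A_i$, or $x'\in A_i$, or one of $x,x'$ belongs to $N_i$. By Lemma \ref{lem-app}\emph{(a)},
\[
 \tfrac12ba^2\le C\,\area\big((A_i\triangle\Pi)\cap B(x_0,2a)\big)+C\mu(N_i).
\]
Letting $i\to\infty$ and then $a\to0$ contradicts (\ref{halfplane}).
\qed

\begin{lemma}\label{lem-flat}
Given $\rho$ and $\eta>0$, there is $\delta>0$ such that every $\delta$-balanced $P$ satisfies
\[
 \|\nu_0-p_0\mu\|_w\le\eta+2\rho,\qquad\sup_{|t|\le1}\|\sigma_{t*}P-P\|_w\le\eta+4\rho.
\]
\end{lemma}

\proof By Definition \ref{def-bal}\emph{(i)}, $\|P-f\tmu\|_w\le2\rho$. So it is enough to prove both estimates for $f\tmu$, with right-hand side $\eta$. Put $\hat f(x):=\int f(x,s)\,ds$ and $\hat e(x):=\int e(x,s)\,ds$. The mean of $\hat f$ on $\M_\alpha$ is $p_0(\alpha)$. Moving along a lift shifts $s$ by an amount that is independent of $s$. Therefore
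\[
 |\hat f(x)-\hat f(x')|\le\hat e(x)+\hat e(x')
\]
for $x,x'$ on a common stable or unstable manifold.

It follows that, for every level $l>0$, the sets $A_l:=\{\hat f>l\}\cap\M_\alpha$ and $N_l:=\{|\hat f-l|\le\hat e\}\cap\M_\alpha$ satisfy the hypothesis of Lemma \ref{lem-hopf}. Moreover $\int\mu(N_l)\,dl\le2\int_{\M_\alpha}\hat e\,d\mu$. The $L^1$ deviation of a function from its mean is at most twice its deviation from a median, so
\[
 \int_{\M_\alpha}|\hat f-p_0|\,d\mu\le2\int_0^\infty\min\{\mu(A_l),\mu(\M_\alpha\setminus A_l)\}\,dl.
\]
Let $K$ be large. For $l\le Kp_0(\alpha)$ we use Lemma \ref{lem-hopf} with a parameter $\eta'$. The other levels contribute at most twice the integral of $\hat f$ over $\{\hat f>Kp_0\}$. This set has measure at most $C/K$ in each cylinder, so (\ref{ui}) applies to it. Summing over $\alpha$, and using $\sum_\alpha p_0(\alpha)\le C$, we obtain
\[
 \mu(|\hat f-p_0|)\le CK\eta'+4C_{\eta'}\delta+C/\log K.
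\]
Choosing $K$, $\eta'$ and $\delta$, in this order, proves the first estimate.

The second estimate comes from the non-integrability of $ds=\sin\ph\,dr$, as in the classical proof of mixing for billiard flows \cite[Chap.~6]{cm}. Let
\[
 Y(x):=x+[\eps/4,\eps/2]\times[-c_0\eps,c_0\eps],\qquad c_0:=\min\{1,\kappa_m\}/8,
\]
and let $\Gamma'$ be the set of $x\in\Gamma_\eps$ such that $\Gamma_\eps$ fills at least half of $Y(x)$. By Lemma \ref{lem-app}\emph{(b)} and Markov's inequality, $\Hz\setminus\Gamma'$ has measure at most $C\eps$ in each cylinder. By (\ref{ui}), $\int_{\M\setminus\Gamma'}\hat f\,d\mu\le\eta/4$ if $j_0$ is large and then $\eps$ is small.

Take $x\in\Gamma'$ and $y\in Y(x)\cap\Gamma_\eps$. The stable and unstable arcs joining $x$, $[x,y]$, $y$, $[y,x]$ bound a quadrilateral in $\Hz$. It contains the parallelogram with opposite vertices $x,y$ and sides of slopes $\pm\kappa_m$. So its $\mu$-measure $a$ satisfies $c\eps^2\le a\le C\eps^2$. By Stokes' theorem, the lift of its boundary that starts at $(x,s)$ ends at $(x,s\pm a)$. Applying Definition \ref{def-bal}\emph{(iii)} to the four sides gives
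\[
 \int|f(x,s+a)-f(x,s)|\,ds\le2\mathcal{E}(x,y),
\]
where $\mathcal{E}(x,y):=\hat e(x)+\hat e([x,y])+\hat e(y)+\hat e([y,x])$.

Let $\psi$ be $1$-Lipschitz with $|\psi|\le1$, and let $|t|\le1$. Writing $t=ja+t'$, with $j$ an integer, $|j|\le C\eps^{-2}$ and $|t'|\le C\eps^2$, we get
\[
 \Big|\int\big(\psi(x,s+t)-\psi(x,s)\big)f(x,s)\,ds\Big|\le C\eps^2\hat f(x)+C\eps^{-2}\mathcal{E}(x,y).
\]
Average over $y$, integrate over $x\in\Gamma'$, and use Lemma \ref{lem-app}\emph{(b)}. After adding the contribution of $\M\setminus\Gamma'$, the result is
\[
 \big|\tmu\big((\psi\circ\sigma_t-\psi)f\big)\big|\le\eta/2+C\eps^2+C\eps^{-2}\delta.
\]
This is at most $\eta$ if $\eps$ and then $\delta$ are small.
\qed

\subsection{Local equilibrium}\label{subs-le}

\proofof{Theorem \ref{thm-main}} Let $\eta\in(0,1)$. Take $\eta'$ from Corollary \ref{cor-weak}, then $\rho\le\eta'/8$, then $\delta$ from Lemma \ref{lem-flat} applied with $\eta'/2$, and finally $L=L(\eta)$ from Proposition \ref{prop-bal}. Every $P\in\fam$ then has a time $n\le L$ at which
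\begin{equation}\label{good}
 \|\nu_n-p_n\mu\|,\quad\|\nu_{n+1}-p_{n+1}\mu\|,\quad\sup_{|t|\le1}\|\sigma_{t*}P_n-P_n\|\ \le\ \eta.
\end{equation}
The last quantity is non-increasing in $n$, which proves the third assertion.

At such a time, the function $w:=p_n\circ T^{-1}-p_{n+1}$ satisfies $\|w\mu\|_w\le\|w\mu\|\le2\eta$. It is locally constant off $\sing^-\cup\partial\M$, and $\sum_\beta\sup_{\M_\beta}|w|\le C$. Test it against the $\eta^{-1/2}$-Lipschitz function
\[
 \mathrm{sign}(w)\,\min\big\{1,\ \eta^{-1/2}d(\cdot,\sing^-\cup\partial\M)\big\},
\]
which differs from $\mathrm{sign}(w)$ on a set of measure at most $C\sqrt\eta$ in each cylinder. With $\mu_{\alpha\beta}:=\mu(\M_\alpha\cap T^{-1}\M_\beta)$, we obtain
\[
 \sum_{\alpha,\beta}\mu_{\alpha\beta}\,|p_n(\alpha)-p_{n+1}(\beta)|=\mu(|w|)\le C\sqrt\eta.
\]
By Lemma \ref{lem-graph} of the Appendix, the weights $\mu_{\alpha\beta}$ are symmetric, and any $\alpha,\beta$ with $d(\alpha,\beta)\le R$ are joined by a chain of odd and bounded length whose weights are bounded below. Each link belongs to boundedly many of these chains. Alternating between $p_n$ and $p_{n+1}$ along them gives
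\begin{equation}\label{grad}
 \sum_{d(\alpha,\beta)\le R}|p_n(\alpha)-p_{n+1}(\beta)|\le C_R\sqrt\eta.
\end{equation}
The terms with $\alpha=\beta$ show that $\mu(|p_n-p_{n+1}|)\le C\sqrt\eta$. Hence (\ref{grad}) holds also with $p_n$ in place of $p_{n+1}$, and, by (\ref{good}), $\|\nu_n-\nu_{n+1}\|\le C\sqrt\eta$. The latter norm is non-increasing in $n$, and $\eta$ is arbitrary. Therefore
\begin{equation}\label{slow}
 \|\nu_n-\nu_{n+1}\|\to0\quad\text{uniformly in }P\in\fam.
\end{equation}

Now let $n$ be any time. Since $P_n\in\fam$, there is $n'\in[n,n+L]$ at which the first two quantities of the theorem are at most $\eta$ and $C_R\sqrt\eta$. Functions which are constant on each cylinder and bounded by 1 belong to $\test$, so
\[
 \mu(|p_n-p_{n'}|)\le\|\nu_n-\nu_{n'}\|\le L\,\|\nu_n-\nu_{n+1}\|.
\]
By (\ref{slow}), the two quantities at time $n$ differ from those at time $n'$ by an amount which tends to zero uniformly. Letting $\eta\to0$ ends the proof.
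\qed

\proofof{Theorem \ref{thm-le}} A regular $F$ with $|F|\le1$ belongs to $\test$ for a suitable modulus. So Theorem \ref{thm-main} gives the result when $\nu$ is the normalized restriction of $\mu$ to a small square away from $\partial\M$. Finite convex combinations of such measures approximate any $\nu\ll\mu$ in total variation. Both quantities in the theorem are convex in $\nu$ (in absolute value) and Lipschitz for this distance, uniformly in $n$.
\qed

\subsection{Infinite mixing for the map}\label{subs-map}

Write $S_NF:=\sum_{j=0}^{N-1}F\circ T^j$. We may assume that $\avg(F)=0$ and $|F|\le1$. Let $\omega$ be a modulus for $F$, large enough that $F\in\test$.

\begin{lemma}\label{lem-lln}
For all $u$ and $Z$, we have $\nu_n(F)\to0$ and $\nu_0(|S_NF|)/N\to0$, uniformly in $P\in\fam(u,Z)$.
\end{lemma}

\proof Given $\eta>0$, tile the plane by squares $V$ whose side $R$ is so large that $|\mu_V(F)|\le\eta$. Replacing $p_n$ by $\mu_V(p_n)$ over each square gives
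\[
 |\mu(Fp_n)|\le\eta+C_R\sum_{d(\alpha,\beta)\le2R}|p_n(\alpha)-p_n(\beta)|.
\]
The first assertion now follows from Theorem \ref{thm-main}.

Next consider $\nu_0(F\cdot F\circ T^n)$, and decompose $\nu_k$ into components $W$, for some $1\le k<n$. By (B1), the oscillation of $F$ on $T^{-k}W$ is at most $\omega(C\lambda^k)$. The components shorter than $\ell$ have total mass at most $Z\ell$. Each of the others is a family in $\fam(u,C/\ell)$, so $\nu_W(F\circ T^{n-k})\to0$ uniformly over them. Since $k$ and $\ell$ are arbitrary, $\nu_0(F\cdot F\circ T^n)\to0$ uniformly in $P\in\fam$. Applying this to all the $P_i$ gives $\nu_0((S_NF)^2)=o(N^2)$, uniformly.
\qed

\proofof{Theorem \ref{thm-map}} \emph{(a)} By Lemma \ref{lem-lln}, (GLM2) holds for the indicators of small squares away from $\partial\M$, uniformly over squares of a given side and a given distance from $\partial\M$. Their span is dense in $L^1$. The functions of a uniform collection are equicontinuous outside any neighborhood of $\sing^+\cup\partial\M$ of fixed width. They can therefore be approximated in $L^1$, to any given precision, by combinations of boundedly many such indicators, with a common side and bounded coefficients.

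\emph{(b)} Let $\{\vartheta_i\}$ be a partition of unity of $\R^2$ by the integer translates of a compactly supported Lipschitz function. The $G\vartheta_i$ form a uniform collection. Summing \emph{(a)} over the $\vartheta_i$ supported in $V$ shows that
\[
 |\mu_V((F\circ T^n)G)|\le C\sup_i|\mu((F\circ T^n)G\vartheta_i)|+C/\mathrm{side}(V)\to0.
\]

\emph{(c)} It suffices to prove convergence $\nu_W$-a.e.\ for every standard segment $W$. Let $W_n$ be the component of $T^nW$ that contains $T^nx$. These components generate a filtration $(\mathcal{F}_n)$ of $(W,\nu_W)$, and the conditional law of $T^nx$ given $\mathcal{F}_n$ is $\nu_{W_n}$. For a large $N$ set
\[
 X_i:=|W_{iN}|^{-1/2},\qquad Y_i:=N^{-1}|S_NF|\circ T^{iN}.
\]
By (B3) and Jensen's inequality, $\mathbb{E}(X_{i+1}\,|\,\mathcal{F}_{iN})\le X_i/2+C$, with $C$ independent of $N$. Also, $\sup_i\mathbb{E}X_i^2<\infty$. The strong law for martingale differences bounded in $L^2$ gives $\limsup_I I^{-1}\sum_{i<I}X_i\le2C$ a.e. So the indices $i$ with $|W_{iN}|<\ell$ have upper density at most $2C\sqrt\ell$.

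Given $\ell$ and $\eta$, let $N$ be large. By Lemma \ref{lem-lln}, $\mathbb{E}(Y_i\,|\,\mathcal{F}_{iN})\le\eta$ whenever $|W_{iN}|\ge\ell$. Furthermore, $Y_i\le1$ differs from an $\mathcal{F}_{(i+1)N}$-measurable function by at most $N^{-1}\sum_{j=1}^N\omega(C\lambda^j)\le\eta$. A second use of the strong law gives
\[
 \limsup_{n\to\infty}\frac{|S_nF|}n\le\limsup_{I\to\infty}\frac1I\sum_{i<I}Y_i\le3\eta+2C\sqrt\ell\qquad\text{a.e.}
\]
Both $\eta$ and $\ell$ are arbitrary.
\qed

\subsection{Infinite mixing for the flow}\label{subs-flow}

\proofof{Theorem \ref{thm-flow}} Assume $\mavg(F)=0$ and $|F|\le1$. The function $F^\tau(x):=\int_0^{\tau(x)}F(\Phi^sx)\,ds$ is regular on $\M$. The integrals of $F^\tau\,d\mu$ and $F\,dm$ over positions in $V$ differ by $O(\mathrm{side}(V))$. Hence $F^\tau$ is global, with $\avg(F^\tau)=0$. Up to a bounded error, the integral of $F$ along a piece of trajectory of duration $t$ is a Birkhoff sum of $F^\tau$ with at most $t/\tau_m+1$ terms. The almost everywhere statement thus follows from Theorem \ref{thm-map}\emph{(c)}. Assertion \emph{(b)} follows from \emph{(a)} as before.

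It remains to prove \emph{(a)}. The map $(x,s)\mapsto\Phi^{-s}x$ identifies $(\X,m)$ with the region $\{-\tau(x)<s\le0\}$ of $(\tM,\tmu)$. A local observable becomes an integrable function on $\tM$, which we approximate by combinations of indicators of cubes. For a uniform collection the approximation is uniform, since the functions are equicontinuous away from $(\sing^+\cup\partial\M)\times\R$ and from the graphs $s=0$, $s=-\tau(x)$.

So let $P$ be the normalized restriction of $\tmu$ to a cube of side $u$ in $\{|s|\le\tau_M+1\}$, at distance at least $u$ from $\partial\tM$. We must show that
\[
 a(t):=\int F(\Phi^{t-s}x)\,dP(x,s)\to0,
\]
uniformly over these cubes. This is an immediate consequence of the two claims
\begin{gather}
 \lim_{t\to\infty}\ \sup_P\sup_{0\le t'\le L}|a(t+t')-a(t)|=0\quad\text{for every }L,\label{fl1}\\
 \lim_{L\to\infty}\ \sup_P\sup_{t\ge0}\Big|\frac1L\int_t^{t+L}a(t')\,dt'\Big|=0.\label{fl2}
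\end{gather}

For (\ref{fl1}), we may replace $F$ by $F_\eps:=\eps^{-1}\int_0^\eps F\circ\Phi^s\,ds$, since this changes $a$ by at most $2\eps/u$. Consider the trajectories issued from the endpoints of a lifted stable manifold of length $\ell$. By (B1), all their future collisions differ by $O(\ell)$ in position, outgoing velocity and time. Their states are therefore $O(\ell)$-close at all later times, except during an interval of length $O(\ell)$ around each collision.

Let $\vartheta:\R\to[0,1]$ be a Lipschitz function equal to 0 on $(-\infty,C]$ and to 1 on $[C+1,\infty)$, for a large $C$. By the above, the functions
\[
 \psi_t(x,s):=F_\eps(\Phi^{t-s}x)\,\vartheta(t-s)
\]
belong to $\test$, for a modulus which depends on $F$ and $\eps$ but not on $t$. The state $\Phi^{t-s}x$ is unchanged by $\tT$, so $a(t)=P_n(\psi_t)$ as soon as $t\ge n\tau_M+C'$. Since $\psi_{t+t'}=\psi_t\circ\sigma_{-t'}$, the claim (\ref{fl1}) follows from the third assertion of Theorem \ref{thm-main}.

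For (\ref{fl2}), let $W_n$ be the component containing $T^nx$, and let $n(t)$ be the first $n\ge0$ such that the clock is at least $t$ on the whole of $W_n$. This is a stopping time for the filtration generated by the components. So the law of $y:=T^{n(t)}x$ is the marginal of a family. We show that $Z_t:=\mathbb{E}(1/|W_{n(t)}|)$ is bounded.

Clocks have bounded oscillation, so the collision number $n(t)$ occurs at time $t+O(1)$. For a large constant $t_1$ we then have $ct_1\le n(t+t_1)-n(t)\le Ct_1$. By (B3),
\[
 Z_{t+t_1}\le\sum_{ct_1\le j\le Ct_1}(C\lambda^jZ_t+C)\le Z_t/2+C'.
\]
Also by (B3), $Z_t$ is bounded on $[0,t_1]$. Hence $\sup_{t\ge0}Z_t\le C$.

Now $\int_t^{t+L}F(\Phi^{t'-s}x)\,dt'=S_JF^\tau(y)+O(1)$, for some random $J\le CL$. Splitting the sum into blocks of length $N$, we get
\[
 |S_JF^\tau(y)|\le\sum_{0\le i\le CL/N}|S_NF^\tau|(T^{iN}y)+CN.
\]
By Lemma \ref{lem-lln}, each term of the sum has mean $o(N)$, uniformly in $i$, $t$ and $P$. Dividing by $L$, and letting $L\to\infty$ and then $N\to\infty$, proves (\ref{fl2}).
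\qed

\appendix

\section{Appendix}

\subsection{Sliding along invariant manifolds}

We use the notation of Section \ref{subs-hopf}. The constants depend on $j_0$.

\begin{lemma}\label{lem-app}
In every cylinder $\M_\alpha$, for small $\eps$:
\begin{itemize}
\item[(a)] the maps $\Sigma^s_t$ and $\Sigma^u_t$, where defined in $\Hz$, change areas by a factor between $C^{-1}$ and $C$;
\item[(b)] $\area(\Hz\setminus\Gamma_\eps)\le C\eps$ and, for every Borel function $e\ge0$,
\[
 \iint_{x,y\in\Gamma_\eps,\ d(x,y)\le\eps}e([x,y])\,dx\,dy\le C\eps^2\int_{\Hz}e\,dx;
\]
\item[(c)] if $W\subset\Hz$ is a segment of length at most 1, along which $dr\,d\ph\ge0$, and $d(W,\partial\Hz)\ge\eps$, then $W\cap\{r^s<\eps\}$ has length at most $C\eps$.
\end{itemize}
\end{lemma}

\proof \emph{(a)} On each line of slope $\kappa_m$, $\Sigma_t^s$ is the holonomy to a parallel line at a fixed distance. The claim follows from (B5) and Fubini's theorem. The case of $\Sigma^u_t$ is symmetric.

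\emph{(b)} The first claim follows from (B4), its time reversal and Fubini's theorem. For the second, fix $y$ and foliate the disc $d(x,y)\le\eps$ by segments of slope $\kappa_m$. On each of them $x\mapsto[x,y]$ is the holonomy to the unstable manifold of $y$. By (B5),
\[
 \int e([x,y])\,dx\le C\eps\int_{|t|\le C\eps}e(\Sigma^u_t(y))\,dt,
\]
where the integrands are set to zero when undefined. Now integrate in $y$ and use \emph{(a)}.

\emph{(c)} Since $W$ need not be unstable, we apply (B4) after one collision. With the index 1 referring to $Tx$, we have \cite[Chap.~2]{cm}
\[
 DT=\frac{-1}{\cos\ph_1}\begin{pmatrix}\tau\kappa+\cos\ph&\tau\\ \tau\kappa\kappa_1+\kappa\cos\ph_1+\kappa_1\cos\ph&\tau\kappa_1+\cos\ph_1\end{pmatrix}.
\]
So $T$ stretches $W$ by at least $c/\cos\ph_1$. The image has slope $\kappa_1+\cos\ph_1/(\tau+b)$, where $b:=\cos\ph\,dr/(\kappa\,dr+d\ph)\ge0$. The function $b$ is uniformly Lipschitz along the image, and so is $\tau$, by (\ref{contact}). Hence the image is unstable and has bounded curvature.

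The segment $W$ is uniformly transversal to $\sing^+$, which cuts it into boundedly many pieces. The image of each piece crosses each strip at most once. Thus $TW$ is a union of u-curves $W_i$ with $\sum_i\sup_{W_i}\cos\ph\le C$. By (B4), the set of $x\in W$ with $r^s(Tx)<C'\eps$ has length $O(\eps)$, for any constant $C'$. So does the set of $x\in W$ within distance $\eps$ of $\sing^+$. Finally, pulling back the homogeneous stable manifold of $Tx$ and using (B1),
\[
 r^s(x)\ge\min\big\{c\,r^s(Tx),\ d(x,\sing^+\cup\partial\Hz)\big\},
\]
which gives the claim.
\qed

\subsection{Chains of scatterers}

\begin{lemma}\label{lem-graph}
The weights $\mu_{\alpha\beta}=\mu(\M_\alpha\cap T^{-1}\M_\beta)$ are symmetric. For every $R$ there is $c>0$ such that, if $d(\alpha,\beta)\le R$ (possibly $\alpha=\beta$), there is a chain $\alpha=\alpha_0,\alpha_1,\ldots,\alpha_j=\beta$ with $j$ odd, $j\le1/c$, and $\mu_{\alpha_i\alpha_{i+1}}\ge c$ for all $i$.
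\end{lemma}

\proof On each cylinder, $\cos\ph\,dr\,d\ph$ is the isometry-invariant measure on oriented lines. So $\mu_{\alpha\beta}$ is the measure of the lines that meet $O_\alpha$ and then $O_\beta$, with no scatterer in between. This is symmetric in $\alpha$ and $\beta$.

Let $\alpha\ne\beta$. Each scatterer contains a disc of radius $1/\kappa_M$, so the lines that meet $O_\alpha$ and later $O_\beta$ have measure bounded below in terms of $R$. There are boundedly many possibilities for the sequence of scatterers crossed in between. One of them is therefore realized by a set of lines of measure at least $c$. This gives a chain with all the required properties, except perhaps the parity.

To adjust the parity, and to treat the case $\alpha=\beta$, we find a closed chain of length three through $\beta$. Let $\Lambda_\theta$ be the tangent line to $O_\beta$ whose outer normal has angle $\theta$. Consider another scatterer within a large fixed distance of $O_\beta$, and let $g(\theta)$ be the signed distance from $\Lambda_\theta$ to one of its two tangents parallel to $\Lambda_\theta$. Then $g^2+(g')^2$ is the squared distance between the two points of tangency, so it is at least $\tau_m^2$. Also $|g''|\le C$. Hence $\{|g|\le\eps\}$ has measure $O(\eps)$.

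For a small constant $\eps$ we can thus choose $\theta$ so that $|g(\theta)|>\eps$ for all these functions $g$, which are boundedly many. By (A3), $\Lambda_\theta$ meets a first scatterer on each side of its point of tangency; call them $O_\gamma$ and $O_{\gamma'}$. All lines within a fixed small distance of $\Lambda_\theta$ meet $O_\gamma$ and $O_{\gamma'}$, and between them they meet either nothing or just $O_\beta$. Both alternatives occur on a set of lines of measure at least $c$. Therefore $\mu_{\beta\gamma},\mu_{\gamma\gamma'},\mu_{\gamma'\beta}\ge c$.
\qed

\end{document}
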